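\documentclass[a4paper,11pt]{amsart}
\usepackage{hyperref,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Billiards in a potential field]{Algebraic Birkhoff conjecture for billiards in a potential field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A particle moves on an analytic Riemannian surface in the field of a non-constant analytic potential and bounces off a closed analytic wall whose reaction is not identically zero. We prove that if this billiard has an additional integral polynomial in velocities, of any degree, then the variables separate and the wall is a coordinate line. The same holds for real-analytic integrals, provided the force points inwards at one point where the wall is strictly convex. The proof starts from the expansion at tangent directions used by Tabachnikov and by Bialy and Mironov, with the energy as an extra algebraic variable.
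\end{abstract}

\maketitle

\section{Motivation and the results}

For which walls, and for which potential forces, does a bouncing particle have a conserved quantity besides the energy? For zero force this is Birkhoff's problem, whose version for integrals polynomial in velocities was posed by Bolotin \cite{B1}, \cite{B2}. In this paper we solve the polynomial version for analytic billiards with a closed wall and a non-constant potential. Neither the metric nor the potential is prescribed.

Let $\gamma$ be a simple closed two-sided curve on a Riemannian surface, and let $V$ be a function on an annulus around $\gamma$. The metric, $\gamma$ and $V$ are assumed real-analytic. The energy is $H=\frac12|v|^2+V$. By an \emph{integral} we mean a real-analytic function $\Phi$, defined in a connected neighbourhood of the set of vectors tangent to $\gamma$, which is constant along trajectories, is unchanged by the reflection at $\gamma$, and satisfies $d\Phi\wedge dH\not\equiv0$. It is called \emph{polynomial} if it is polynomial in velocities.

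\begin{example}\label{example}
Suppose that in some coordinates near $\gamma$, with $x$ periodic,
\begin{equation}\label{sep}
ds^2=(a(x)+b(y))(dx^2+dy^2),\quad V=\frac{A(x)+B(y)}{a(x)+b(y)},\quad \gamma=\{y=0\}.
\end{equation}
Then $p_y^2+2B(y)-2b(y)H$ is a quadratic integral. We call such a billiard \emph{separable}. An ellipse with a Hooke force at the centre, or with Newtonian centres at the foci, is of this kind. For these and further examples see \cite{KT}, \cite{K}, \cite{TZ}.
\end{example}

Without a potential the following converse is known.

\begin{theorem}[Bialy, Mironov \cite{BM1}, \cite{BM2}; Glutsyuk \cite{G1}]\label{old}
Let $V=0$, and let the surface be the plane, the sphere or the hyperbolic plane. If $\gamma$ is not a geodesic and the billiard has a polynomial integral, then $\gamma$ lies on a conic.
\end{theorem}

For $V=0$ in the plane, a proof of Birkhoff's conjecture for tables with a collar of caustics has recently been announced in \cite{O}. The suggestion that Liouville coordinate lines should replace conics on a general surface is due to Glutsyuk, Izmestiev and Tabachnikov \cite{GIT}. In the presence of a force, the rigidity results known to us concern either quadratic integrals or one specific potential. The closest are \cite{BBDT} for the Kepler problem and \cite{BT} for two centres, which work on a fixed energy level by symbolic dynamics. To our knowledge it was not known, even for an elliptic wall in the plane, whether a non-separable potential can have an integral of higher degree.

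Let $\nu$ be the inner unit normal of $\gamma$ and $k$ the geodesic curvature. A particle sliding along $\gamma$ with velocity $v$ feels the \emph{reaction}
$$k|v|^2+\partial_\nu V.$$
The reaction vanishes identically if, for instance, $\gamma$ is the mirror of a symmetry of the system. The billiard then inherits integrals from the system without the wall, so this degenerate situation has to be set aside. Our main result is the following.

\begin{theorem}\label{main}
Suppose that $V$ is not constant and that the reaction is not identically zero. Then the billiard has a polynomial integral if and only if it is separable.
\end{theorem}

\begin{corollary}\label{plane}
In the Euclidean plane, a billiard with a potential has a polynomial integral exactly in two cases: $\gamma$ is an ellipse and $V$ separates in the confocal elliptic coordinates, or $\gamma$ is a circle and $V=A(\varphi)/r^2+B(r)$ in the concentric polar coordinates.
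\end{corollary}

If the force can pull a sliding particle off the wall, the integral need not be polynomial.

\begin{theorem}\label{analytic}
Suppose that $k\,\partial_\nu V<0$ at some point of $\gamma$. Then the billiard has a real-analytic integral if and only if it is separable.
\end{theorem}

This hypothesis holds for every plane table in a non-vanishing attracting central field: take the point of $\gamma$ farthest from the centre.

We borrow the key idea of Bialy and Mironov \cite{BM2}, which goes back to Tabachnikov \cite{T}. One expands the invariance of the integral at the tangent direction and recognizes the first nontrivial term as a complete derivative along the curve. The resulting identity restricts the zeros of each of its factors. In \cite{BM2} the factor of interest is a Hessian. Here it is the reaction, regarded as a function of the energy.

Take conformal coordinates with $\gamma=\{y=0\}$ and $ds^2=\lambda(dx^2+dy^2)$, and denote the momenta by $p,q$. After a change of time, the motion with energy $E$ is given by
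\begin{equation}\label{flow}
\dot x=p,\quad \dot y=q,\quad \dot p=\tfrac12\Lambda_x,\quad \dot q=\tfrac12\Lambda_y,\qquad p^2+q^2=\Lambda,
\end{equation}
where $\Lambda=2\lambda(E-V)$. On the wall
\begin{equation}\label{reaction}
\Lambda_y=-2\lambda^{3/2}\bigl(2k(E-V)+\partial_\nu V\bigr).
\end{equation}

By reversibility, either the part of $\Phi$ even in velocities or the square of its odd part is an integral. So we always assume that $\Phi$ is even. On the wall it is then even in $p$ and in $q$ separately, and substituting $p^2=\Lambda-q^2$ we get
$$\Phi|_{y=0}=\sum_{j\ge0}a_j(x,E)\,q^{2j}.$$
The functions $a_j$ are analytic near the connected set $\{E\ge V(x,0)\}$. They are polynomial in $E$ if $\Phi$ is polynomial.

\begin{theorem}\label{identity}
Suppose that the reaction is not identically zero. Then $a_j\not\equiv0$ for some $j\ge1$, and for the least such $j$
\begin{equation}\label{key}
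\partial_x\left(a_j(x,E)^3\,\Lambda_y(x,0,E)^{2j}\right)=0.
\end{equation}
\end{theorem}

We shall deduce from (\ref{key}) that the wall is itself a trajectory for one value of the parameter $E$. The second ingredient is a study of the integral near that trajectory.

\begin{theorem}\label{core}
Consider the system (\ref{flow}) with $\Lambda=\Lambda_0+E\Lambda_1$, where $\Lambda_0,\Lambda_1$ are analytic near the circle $\gamma=\{y=0\}$ and
$$\partial_y\Lambda_0=0,\qquad \partial_y\Lambda_1\ne0\qquad\text{everywhere on }\gamma.$$
Let $F(x,y,p,q,E)$ be analytic near $\{y=q=E=0,\ p^2=\Lambda_0\}$, constant along the solutions of (\ref{flow}), and even in each of $p,q$ when $y=0$. Assume that $F$ is not a function of $E$ alone on any open part of $\{p^2+q^2=\Lambda\}$. Suppose that one of the following holds:

(a) $\Lambda_0>0$ at some point of $\gamma$;

(b) $\Lambda_0$ vanishes on $\gamma$ but not identically, and $\Lambda_1>0$.

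\noindent Then $\Lambda_{xy}\equiv0$ in suitable conformal coordinates in which $\gamma=\{y=0\}$.
\end{theorem}

We first derive the main results from these two theorems.

\begin{proof}[Proof of Theorem \ref{analytic}]
One direction is Example \ref{example}. Conversely, let $\Phi$ be an integral and let $k\partial_\nu V<0$ at $x_1$. By (\ref{reaction}), $\Lambda_y$ vanishes on the graph of
$$E_*(x)=V-\frac{\partial_\nu V}{2k},$$
and $E_*>V$ at $x_1$. By (\ref{key}), near $(x_1,E_*(x_1))$ the product $a_j^3\Lambda_y^{2j}$ is a non-zero analytic function of $E$ alone. Its zeros are isolated, so $E_*$ is constant. Adding a constant to $V$, we make $E_*=0$.

Put $\Lambda_0=-2\lambda V$ and $\Lambda_1=2\lambda$. Then $\partial_y\Lambda_0=0$ on an arc of $\gamma$, hence on all of $\gamma$. For generic $E>\max_\gamma V$ the product $a_j^3\Lambda_y^{2j}$ is a non-zero constant on $\gamma$, so $\partial_y\Lambda_1$ has no zeros there. Finally, $\Lambda_0>0$ at $x_1$. By Theorem \ref{core}(a) with $F=\Phi$, each of $\lambda$ and $\lambda V$ is a sum of a function of $x$ and a function of $y$. This is (\ref{sep}).
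\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\Phi$ is polynomial, then (\ref{key}) holds for all real $E$. Suppose first that $k\not\equiv0$. The preceding argument, applied near any point where $k\neq0$, again allows us to assume that $\partial_y\Lambda_0=0$ and $\partial_y\Lambda_1\ne0$ on $\gamma$. If $V<0$ somewhere on $\gamma$, we apply Theorem \ref{core}(a). If $V>0$ somewhere on $\gamma$, we apply it to the potential $-V$, which has the real integral $\Phi(x,y,ip,iq)$. If $V=0$ on $\gamma$, we apply Theorem \ref{core}(b).

Now let $k\equiv0$. Then $\partial_\nu V$ has no zeros, by (\ref{key}). Decompose $\Phi=\sum_{i=0}^m\Phi_{2i}$ into parts homogeneous in velocities. The function $F=\sum E^{m-i}\Phi_{2i}$ is conserved by the billiard with potential $EV$. On the energy level $\frac12$ this system is (\ref{flow}) with $\Lambda_0=\lambda$ and $\Lambda_1=-2\lambda V$, so Theorem \ref{core}(a) applies once more.
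\end{proof}

\begin{proof}[Proof of Corollary \ref{plane}]
For constant $V$ use Theorem \ref{old}. Otherwise Theorem \ref{main} applies, since $k\not\equiv0$. By a classical theorem (see \cite[Theorem 2]{GIT}), the coordinate net of a flat metric of the form (\ref{sep}) consists of confocal central conics, of confocal parabolas, of concentric circles and their radii, or of straight lines. Only the first and the third contain a closed curve.
\end{proof}

Section \ref{tangent} contains the proof of Theorem \ref{identity}. The two cases of Theorem \ref{core} are proved in Sections \ref{moving} and \ref{rest}.

\section{Proof of Theorem \ref{identity}}\label{tangent}

The following lemma is our form of the computation in \cite{T}, \cite{BM2}.

\begin{lemma}\label{lemmaA}
Let $Y=a(x,y,q)\partial_x+q\partial_y-b(x,y)\partial_q$ be analytic near an interval of the axis $y=q=0$, and let the restrictions $a_0,b_0$ of $a,b$ to this interval have no zeros. Let $G\not\equiv0$ be analytic, with $YG=0$ and $G(x,0,q)$ even in $q$. Then for some $j\geq0$
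$$G(x,0,q)=c(x)q^{2j}+O(q^{2j+2}),$$
where $c^3b_0^{2j}$ is a non-zero constant.
\end{lemma}

\begin{proof}
Give $q$ weight 1 and $y$ weight 2. Write $G=G_m+G_{m+1}+\dots$ accordingly, with $G_m\not\equiv0$. We have $Y=Y_-+a_0\partial_x+\dots$, where $Y_-=q\partial_y-b_0\partial_q$ lowers the weight by one and the omitted terms raise it. Hence
$$Y_-G_m=0,\qquad Y_-G_{m+1}+a_0\,\partial_xG_m=0.$$
The first equation gives $m=2j$ and $G_m=c(x)(q^2+2b_0y)^j$. The term $G_{m+1}$ has odd weight, so by evenness it vanishes at $y=0$. Integrate the second equation along the arc $q^2+2b_0y=1$, $|q|\le1$, on which $Y_-=-b_0\,d/dq$. We obtain
$$0=\int_{-1}^1(c'+2jc\,b_0'\,y)\,dq=2c'+\frac{4j}{3}\,c\,\frac{b_0'}{b_0}.$$
This says that $(c^3b_0^{2j})'=0$.
\end{proof}

Where $p>0$ we use $(x,y,q,E)$ as coordinates, with $p=\sqrt{\Lambda-q^2}$. The system (\ref{flow}) becomes the vector field
\begin{equation}\label{X}
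X=p\,\partial_x+q\,\partial_y+\tfrac12\Lambda_y\,\partial_q.
\end{equation}
Choose a small rectangle of values $(x,E)$ for which $\Lambda>0$ and $\Lambda_y\ne0$ on the wall. At $y=q=0$ we have $\Phi_q=0$, so $X\Phi=0$ gives $\Phi_x=0$ there. Thus $\Phi|_{y=q=0}=f(E)$. Since $d\Phi\wedge dH\not\equiv0$, for generic $E$ the function $\Phi-f(E)$ is not identically zero. Lemma \ref{lemmaA} applied to it gives (\ref{key}) in the rectangle, and hence everywhere by analyticity. Theorem \ref{identity} follows.

\section{Proof of Theorem \ref{core}(a)}\label{moving}

We begin with two normalizations, which are used in case (b) as well.

A change of parameter $x\mapsto\phi(x)$ extends to a conformal change of coordinates, which divides $\Lambda_y|_{y=0}$ by $(\phi')^3$. We choose it so that $\partial_y\Lambda_1=-2$ on $\gamma$. Then
\begin{equation}\label{Lambda}
\Lambda(x,y,E)-\Lambda(x,0,E)=-2Ey-K(x)y^2+\dots,
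\end{equation}
where the omitted terms have degree at least 3 in $(y,E)$. Next, as in Section \ref{tangent}, $F|_{y=q=0}$ is locally a function of $E$. We subtract this function from $F$.

In case (a) the system with $E=0$ has a non-constant solution with $y=q=0$. Denote it by $x(t)$, and put $p_0=\dot x$. Since $\gamma$ is closed, it is defined for all $t\in\mathbb R$. Fix a small interval $\Delta$ on which $p_0>0$, and use $t\in\Delta$ as a coordinate in place of $x$. Let $\mathcal O$ be the ring of analytic functions on $\Delta$. Then $F$ is a non-zero element of $\mathcal O[[y,q,E]]$ which vanishes at $y=q=0$. By (\ref{X}),
$$X=X_0+\dots,\qquad X_0=\partial_t+q\partial_y-(Ky+E)\partial_q,$$
where the omitted terms raise the degree in $(y,q,E)$.

Let $Q(t,q,E)$ be the restriction of $F$ to the wall. There $F$ is an analytic function of $(x,p^2,q^2,E)$, and $p^2=\Lambda-q^2$. The set $\gamma\cap\{\Lambda_0\ge0\}$ is compact. Therefore \emph{the Taylor coefficients of $Q$ in $(q,E)$ extend to bounded analytic functions of $t\in\mathbb R$.}

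\subsection{The limiting outer billiard.}
We need the following theorem. It was proved by Glutsyuk and Shustin \cite{GS} for closed convex curves. For arcs it is a special case of Glutsyuk's theorem on rationally integrable dual billiards \cite{G2}.

\begin{theorem}\label{outer}
Let $\Gamma$ be an analytic arc of non-zero curvature in the affine plane. Suppose that a non-constant polynomial takes equal values at $M+w$ and $M-w$ for all $M\in\Gamma$ and $w\in T_M\Gamma$. Then $\Gamma$ lies on a conic.
\end{theorem}

The solutions of $\ddot y+K(x(t))\,y+1=0$ form an affine plane. Let $\Gamma(t)$ be the solution whose data $(y,\dot y)$ at time $t$ are $(0,0)$. Differentiating this condition, we find that $\Gamma'(t)$, $\Gamma''(t)$, $\Gamma'''(t)$ are the solutions of the homogeneous equation with data $(0,1)$, $(-1,0)$, $(0,-K)$ at time $t$. So the Wronskian of $\Gamma'$ and $\Gamma''$ equals 1, and $\Gamma'''=-K\Gamma'$. In other words, $t$ is the affine arc length of $\Gamma$ and $K$ is its affine curvature.

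The lowest homogeneous part of $F$ is annihilated by $X_0$. At $E=1$ it therefore defines a non-zero polynomial on the plane of solutions, which vanishes on $\Gamma$. The point $\Gamma(t)+q\Gamma'(t)$ is the solution with data $(0,q)$ at time $t$. So the evenness of $Q$ in $q$ gives exactly the hypothesis of Theorem \ref{outer}. Hence $\Gamma$ is an arc of a conic, and $K$ is constant. Rescaling $(x,y)$ and $E$, we may assume that $K\in\{-1,0,1\}$.

\subsection{The first non-separated term.}
From now on we suppose that $\Lambda_{xy}\not\equiv0$ and look for a contradiction. Let $C$ be the lowest homogeneous part of the $t$-derivative of (\ref{Lambda}). Since $K$ is constant and $\Lambda$ is linear in $E$,
$$C=c_1(t)Ey^{d-1}+c_0(t)y^d\not\equiv0,\qquad d\ge3,$$
with $c_0,c_1$ analytic on $\mathbb R$. The function
\begin{equation}\label{J}
J=q^2-\Lambda(x,y,E)+\Lambda(x,0,E)
\end{equation}
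equals $q^2$ on the wall. Its lowest part is $I=q^2+Ky^2+2Ey$, and the lowest part of $XJ$ is $-C$.

Fix $t_0\in\Delta$ and write $Q(t_0,q,E)=\mathcal P(q^2,E)$. This series is non-zero, by Lemma \ref{lemmaA} applied to the lowest part of $F$. Let $P(q^2,E)$ be its lowest homogeneous part, and let $w$ be the degree of that part. We abbreviate $P(\cdot,1)$ to $P$. Since $P(0)=0$, we have $P'\not\equiv0$.

Let $G$ be the lowest homogeneous part of $F-\mathcal P(J,E)$. It vanishes for $t=t_0$, $y=0$, so $X_0G\ne0$ by Lemma \ref{lemmaA}. Hence $X_0G$ is the lowest part of $-X\mathcal P(J,E)$. It follows that $\deg G=w+d-2$ and that, at $E=1$,
\begin{equation}\label{coh}
X_0G=P'(I)\,C.
\end{equation}
Introduce the even rational function of $q$
$$g(t,q)=\frac{G|_{y=0,\,E=1}}{P'(q^2)}.$$
With $s=q/E$, the lowest homogeneous parts of $Q$ and $Q_t$ are
\begin{equation}\label{Q}
Q=E^wP(s^2)+\dots,\qquad Q_t=E^{w+d-2}P'(s^2)\,g_t(t,s)+\dots
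\end{equation}

\begin{lemma}\label{order}
If $g_t$ is a polynomial in $q$, then it is non-zero and divisible by $q^{2d-2}$.
\end{lemma}

\begin{proof}
Put $E=1$. For small $q>0$, the orbit of $X_0$ through $(t,0,q)$ returns to the wall with velocity $-q$ after a time $T=2q+O(q^3)$. By (\ref{coh}),
$$g(t+T,q)-g(t,q)=\int_0^TC(t+\sigma,y(\sigma))\,d\sigma.$$
Let $c(t)y^i$ be the non-zero term of $C$ with the least exponent, so that $i\ge d-1$. The right hand side equals
$$c(t)\,q^{2i+1}\int_0^2(\sigma-\sigma^2/2)^i\,d\sigma+O(q^{2i+2}).$$
The leading term of the left hand side is that of $2q\,g_t$. So $g_t$ has order exactly $2i$ in $q$.
\end{proof}

We now turn to upper bounds for the degree of $g_t$. Put $E=1$. Integrating $C$ along the orbits of $X_0$, we get a solution of $X_0G_1=C$ which is a polynomial of degree at most $d$ in $(y,q)$ and is analytic in $t\in\mathbb R$. Then $G_2=G-P'(I)G_1$ is a polynomial in $(y,q)$ with $X_0G_2=0$. Denoting the restrictions to the wall by $g_1,g_2$, we have
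\begin{equation}\label{split}
g=g_1+\frac{g_2}{P'(q^2)},\qquad \deg_qg_1\le d.
\end{equation}
By analyticity this holds for all real $t$.

\subsection{The case $K\le0$.}
The coefficients of $g_2$ are polynomials in $t$ if $K=0$, and polynomials in $e^{\pm t}$ if $K=-1$. Such a function is bounded on $\mathbb R$ only if it is constant.

Expand $g$ in partial fractions with respect to $q$. The coefficients are bounded in $t$, because the numerator of $g$ comes from a homogeneous part of $Q(t,q,E)-Q(t_0,q,E)$. The term $g_1$ contributes neither to the polar parts nor to the powers $q^m$ with $m>d$. So these coefficients are constant. Thus $g_t$ is a polynomial of degree at most $d<2d-2$, contrary to Lemma \ref{order}.

\subsection{The case $K=1$.}
Now $G_2$ is a polynomial in $Z=e^{it}(1+y+iq)$ and $\bar Z$, and $Z\bar Z=1+I$. Therefore
$$\frac{g_2}{P'(q^2)}=\sum_n\rho_n(q^2)\,e^{int}\,(1+iq\operatorname{sgn}n)^{|n|},$$
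a finite sum with rational functions $\rho_n$. Take the odd part of (\ref{split}) in $q$ and use the linear independence of the exponentials. We find that, for $n\ne0$,
$$\rho_n(q^2)\left((1+iq)^{|n|}-(1-iq)^{|n|}\right)$$
is a polynomial of degree at most $d$. The second factor has degree at least $|n|-1$. Its roots are simple and have the form $\tan(\pi m/n)$ with integer $m$. The even function $\rho_n(q^2)$ cannot have a simple pole at $0$.

We conclude that $g_t=O(q^{d+1})$ at infinity, and that its poles are among the points $\pm\tan\alpha$ with $\alpha\in\pi\mathbb Q$, $0<\alpha<\pi/2$. Two lemmas complete the argument.

\begin{lemma}\label{finite}
The function $g_t$ has no pole at these points.
\end{lemma}

\begin{lemma}\label{infinite}
It is impossible that $d=3$ and $g_t=\beta(t)q^4$ with $\beta\not\equiv0$.
\end{lemma}

Indeed, Lemmas \ref{finite} and \ref{order} give $2d-2\le d+1$. So $d=3$ and $g_t=\beta(t)q^4\not\equiv0$, contrary to Lemma \ref{infinite}.

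Both lemmas concern resonances. We treat them by the standard device of writing a map close to the identity as a formal flow (see, for instance, \cite{Ta}). The maps are built as follows.

Consider a chain of arcs of solutions of (\ref{flow}) close to the trajectory $x(t)$. Each arc goes from the wall to the wall, forwards or backwards in time, and is allowed to pass on either side of $\gamma$. At the junctions we may reflect $q\mapsto-q$. An arc issuing from the wall satisfies
$$y(T)=q\sin T-E(1-\cos T)+O(q^2+E^2).$$
We shall use only simple roots of the leading term. By the implicit function theorem, the durations are then analytic in the rescaled variables chosen below.

If the total duration $T$ is close to zero, the chain defines a map $\Psi$ of the variables $(t,q)$ at fixed $E$, under which $t$ increases by $T+O(|q|+|E|)$. This map preserves $Q$. Also $\Psi^*(p\,dx)-p\,dx$ is the differential of the action of the chain. In particular, $\Psi$ preserves
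$$\omega=dp\wedge dx=\frac{p_0}{p}\,q\,dt\wedge dq.$$
In both proofs $\Psi^*-1$ raises the order in a ring of formal series. So the series $\xi=\log\Psi^*$ converges and is a formal vector field. It annihilates $Q$ and $E$, and its Lie derivative on forms is again $\log\Psi^*$.

\begin{proof}[Proof of Lemma \ref{finite}]
By evenness it suffices to treat $s_0=\tan\alpha$, where $\alpha=\pi m/n$. Use the variables $t$, $s=q/E$, $E$, with $s$ near $s_0$. Make $n$ flights of duration $2\arctan s+O(E)$, each followed by a reflection. Then make one backward flight of duration $2\pi m+O(E)$. This gives
$$\Psi(t,s)=\bigl(t+2n(\arctan s-\alpha),\ s\bigr)+O(E).$$
We work in $\mathcal O[[s-s_0,E]]$, giving $s-s_0$ weight 1 and $E$ weight 2. The field $\xi=2n(\arctan s-\alpha)\partial_t+O(E)$ preserves the form $E^{-2}\omega=(s+O(E))\,dt\wedge ds$. So it has a Hamiltonian, which up to a constant factor is
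$$h=A(s)+O(E),\qquad A(s)=(1+s^2)(\arctan s-\alpha)-(s-s_0).$$
We have $A(s_0)=A'(s_0)=0$ and $A''(s_0)>0$. By the Morse lemma with parameters, $h=u^2+r(t,E)$ for a formal coordinate $u=u_0(s)+O(E)$ with $u_0^2=A$. In the coordinates $(t,u)$ the equation $\xi Q=0$ reads
\begin{equation}\label{morse}
2u\,Q_t=r_t\,Q_u.
\end{equation}

Suppose that $r_t\ne0$. The part of $Q$ odd in $u$ also satisfies (\ref{morse}). Looking at its term of least degree in $u$, we see that it vanishes. By (\ref{Q}), $P(s^2)$ is then invariant under the involution $s\mapsto s^*$ defined by $u_0(s^*)=-u_0(s)$. So $s^*$ is an algebraic function of $s$.

Continue the identity $A(s^*)=A(s)$ on the Riemann surface of this function, along a loop around one point where $s=i$. Then $\arctan s$ changes by $\pi\kappa$ with an integer $\kappa\neq0$, and $\arctan s^*$ changes by $\pi\kappa^*$ with an integer $\kappa^*$. Hence
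$$\kappa(1+s^2)=\kappa^*\bigl(1+(s^*)^2\bigr).$$
At $s=s_0$ we get $\kappa=\kappa^*$. So $s^*=s$ near $s_0$, which is false.

Thus $r_t=0$, and $Q$ is a series in $u$ and $E$ alone. In the original coordinates this means that $Q_t=(u_t/u_s)Q_s$, where $u_t/u_s\in\mathcal O[[s-s_0,E]]$. By (\ref{Q}), the coefficient of $E^{d-2}$ in $u_t/u_s$ is $g_t/2s$. So $g_t$ is regular at $s_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{infinite}]
Assume the contrary. Use the variables $t$, $q$, $e=E/q$, and the ring $\mathcal A=\mathcal O[[q,e]]$ filtered by total degree. At fixed $E=qe$ we have
$$df=f_t\,dt+\delta f\,\frac{dq}{q},\qquad \delta=q\partial_q-e\partial_e.$$
Reflect, fly forwards for the time $\pi+2\arctan e+O(q)$, reflect again, and fly backwards for the time $\pi-2\arctan e+O(q)$. The resulting map $\Psi$ adds $4\arctan e+O(q)$ to $t$, and multiplies $q$ and $e$ by $1+O(q)$. Hence
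$$\xi=(4\arctan e+O(q))\,\partial_t+O(q)\,\delta.$$
Since $(\Psi^*-1)(p\,dx)\in d\mathcal A$, also $L_\xi(p\,dx)\in d\mathcal A$. So $i_\xi\omega=4\,dh$ for some $h\in\mathcal A$, and
$$\delta h=q^2\arctan e+O(q^3),\qquad h_t=O(q^3).$$
After subtracting a polynomial in $E$ we obtain
$$h=q^2B(e)+q^3h_3(t,e)+O(q^4),\qquad B(e)=\tfrac12\bigl((1+e^2)\arctan e+e\bigr).$$
The series $f=Q$ satisfies $\xi f=0$, that is,
\begin{equation}\label{commute}
f_t\,\delta h=h_t\,\delta f.
\end{equation}
Substitute (\ref{Q}) and compare the lowest powers of $q$. This gives $2\partial_th_3=\beta(t)\,e^{-1}\arctan e$. Therefore $b(t)=h_3(t,0)$ is not constant. The part of $h$ of least total degree is $v=q^2e+b(t)q^3$.

We claim that every solution $f\in\mathcal A$ of (\ref{commute}) is a power series in $h$ and $E$ with constant coefficients. Let $\hat f$ be the part of $f$ of least total degree $m$. It satisfies (\ref{commute}) with $v$ in place of $h$. Put $e=1/q$. Then $\hat f$ is a Laurent polynomial in $q$ whose Jacobian with $v=q+b(t)q^3$ vanishes. So near $q=0$ we have $\hat f=\phi(v)$, with $\phi$ independent of $t$.

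For each $t$ with $b(t)\ne0$, this formula shows that $\phi$ is algebraic and that its finite branch points are critical values of $v$. These values are the roots of $v^2=-4/(27b(t))$, and they move with $t$. Hence $\phi$ has no finite branch points and is rational. Moreover, $v$ takes every complex value at some $q\ne0$, where $\hat f$ is finite. So $\phi$ is a polynomial, $\phi=\sum\phi_iv^i$.

Restoring homogeneity, we get $\hat f=\sum\phi_i\,v^iE^{(m-3i)/2}$. The exponents of $E$ are integers by parity. They are non-negative because $\hat f$ has no pole at $e=0$. Subtracting $\sum\phi_i\,h^iE^{(m-3i)/2}$ from $f$ raises its order, and the claim follows by induction.

Thus $Q=\sum\phi_{ij}h^iE^j$. The function $B$ is transcendental, so the functions $B^ie^j$ are linearly independent. Comparing the lowest powers of $q$, we get
$$\sum_{2i+j=w}\phi_{ij}\,B(e)^ie^j=e^wP(e^{-2}).$$
By the same independence, only $i=0$ can occur. Then $P$ is constant, a contradiction.
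\end{proof}

This finishes the proof of Theorem \ref{core}(a).

\section{Proof of Theorem \ref{core}(b)}\label{rest}

In this case the wall consists of equilibria, and
$$\Lambda_0=-c(x)y^l+O(y^{l+1}),\qquad l\ge2.$$
We keep the two normalizations made at the start of Section \ref{moving}, and work over an interval on which $c\ne0$. Substitute
$$(y,q,E)\longmapsto(\varepsilon^2y,\ \varepsilon^lq,\ \varepsilon^{2l-2}).$$
Then $p=\varepsilon^{l-1}(\mu+O(\varepsilon^2))$, where $\mu=\sqrt{\Lambda_1(x,0)}$. After division by suitable powers of $\varepsilon$, the field (\ref{X}), the function (\ref{J}) and the integral become
$$X=X_0+\varepsilon\mu\,\partial_x+O(\varepsilon^2),\qquad J=I+O(\varepsilon^2),\qquad F=F_0+O(\varepsilon).$$
Here all coefficients of the powers of $\varepsilon$ are polynomial in $(y,q)$, we have $F_0\not\equiv0$, and
$$X_0=q\partial_y-\tfrac12U_y\partial_q,\qquad I=q^2+U,\qquad U=2y+c(x)y^l.$$

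Every polynomial in $(y,q)$ can be written uniquely as $R_0(y,I)+qR_1(y,I)$, and
$$X_0(R_0+qR_1)=q\,\partial_yR_0+LR_1,\qquad LR=(I-U)\,\partial_yR-\tfrac12U_yR.$$
The leading term of $Ly^i$ in $y$ is $-c\,(i+l/2)\,y^{i+l-1}$. So $L$ is injective, and the kernel of $X_0$ consists of the polynomials in $I$. In particular, $F_0$ is a polynomial in $I$ without constant term, with coefficients depending on $x$.

Suppose that $\Lambda_{xy}\not\equiv0$. Then the $x$-derivative of (\ref{Lambda}) has a leading term $\varepsilon^{2d}C$, where
$$C=c_1(x)y^{d-l+1}+c_0(x)y^d\not\equiv0,\qquad d\ge l.$$
If $d=l$ then $c_1=0$, because $\partial_y\Lambda_1$ is constant on $\gamma$. Putting $n=2(d-l)$, we have $XJ=-\varepsilon^{n+1}\mu C+\dots$.

Choose $x_0$ at which the polynomials $F_0$ and $C$ are both non-zero. Write $F|_{x=x_0,\,y=0}=\mathcal P(q^2,\varepsilon)$ and $P=\mathcal P(\cdot,0)$, so that $P'\not\equiv0$. The series $D=F-\mathcal P(J,\varepsilon)$ is even in $q$ on the wall, and
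$$XD=\varepsilon^{n+1}\mu P'(I)\,C+\dots$$
Let $m$ be the smaller of $n$ and the order of $D$ in $\varepsilon$, and write $D=\varepsilon^mD_0+\varepsilon^{m+1}D_1+\dots$. Then $X_0D_0=0$. So $D_0=P_1(x,I)$, with $P_1(x_0,\cdot)=0$.

If $m<n$, then $d>l$, so $c$ is constant and $X_0D_1+\mu\,(\partial_xP_1)(x,I)=0$. Integrating along the short orbits of $X_0$ from the wall to the wall, we get $\partial_xP_1=0$. Hence $D_0=0$, which contradicts the choice of $m$. Therefore $m=n$, and at $x=x_0$
\begin{equation}\label{slow}
X_0D_1=\mu P'(I)\bigl(C-\rho(I)\bigr),\qquad \rho=\frac{(\partial_xP_1)(x_0,\cdot)}{P'}.
\end{equation}

The part of (\ref{slow}) even in $q$ has the form $C=LR+\rho(I)$, where $R$ is polynomial in $y$ and rational in $I$. Thus $\rho$ is the unique remainder of degree less than $l-1$ in $y$ obtained by reducing $C$ modulo the polynomials $Ly^i$. Their leading coefficients are non-zero constants. If $y$ has weight 1 and $I$ has weight $l$, the reduction never increases the weight. So $\rho$ is a polynomial of degree at most $d/l$.

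On the other hand, integrating (\ref{slow}) along the short orbits shows that, for small $I>0$, $\rho(I)$ is the time average of $C$ over such an orbit. As in Lemma \ref{order}, this average has order exactly $i$ in $I$, where $y^i$ is the lowest power present in $C(x_0,\cdot)$. If $d>l$, then $i\ge d-l+1>d/l$. If $d=l$, then $i=l>1=d/l$. In both cases the order of $\rho$ exceeds its degree, which is impossible. Theorem \ref{core} is now fully proved.

\begin{remark}
In case (a) we needed the trajectory $x(t)$ to stay on the wall for all time, so our theorems do not cover walls with corners. They also say nothing about integrals defined on a single energy level, or about constant potentials on surfaces of variable curvature. It would be interesting to know whether Theorem \ref{analytic} remains true when the force presses the particle against the wall everywhere.
\end{remark}

\end{document}
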